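\documentclass[11pt,reqno]{amsbook}
\usepackage{amssymb,amsthm}

\newcommand{\GW}{\mathrm{GW}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\DT}{\mathrm{DT}^{q}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\qf}[1]{\langle #1\rangle}

\numberwithin{section}{chapter}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
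\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Quadratic Donaldson--Thomas Invariants as Weighted Euler Characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Behrend proved that the virtual count of a projective scheme with a symmetric obstruction theory is its Euler characteristic, weighted by a constructible function. Later, Levine refined the virtual count, in the presence of an orientation, to an element of the Grothendieck--Witt ring of the ground field. We prove the analogue of Behrend's theorem for this refined count over every field of characteristic zero: it is the integral of an \'etale local constructible function whose values are quadratic forms. This is done by constructing an Euler calculus for such functions and identifying them with Chow--Witt cycles on conic Lagrangians. For a critical locus we compute the function from a log resolution. Over $\R$ it is the Euler characteristic of the motivic vanishing cycle, while over $\Q$ it also involves the square classes of the multiplicities of the resolution.
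\end{abstract}

\maketitle
\tableofcontents

\chapter*{Introduction}

Donaldson--Thomas invariants are degrees of the virtual classes of Behrend and Fantechi (\cite{BF}). For a Calabi--Yau threefold the obstruction theory is symmetric, and Behrend (\cite{Beh}) showed that in this case the degree is an Euler characteristic weighted by a constructible function. The invariant can then be computed one stratum at a time, and it makes sense for moduli spaces which are not proper. On a critical locus, Behrend's function is the Euler characteristic of the vanishing cycles, a fact which underlies the motivic invariants of \cite{BBS}.

Levine (\cite{LevCone}) constructed virtual classes in motivic homotopy theory. For a projective $k$-scheme $Z$ with an oriented obstruction theory of rank zero, they give a count $\DT(Z)$ in the Grothendieck--Witt ring $\GW(k)$. Its rank is the usual count, and for $k=\R$ its signature is a virtual count of real points. Levine and Viergever (\cite{LV}) computed such counts on toric threefolds by localization. A second refinement was studied by Espreafico and Walcher (\cite{EW}), who apply the quadratic Euler characteristic $\chi_c\colon K_0(\Var_k)\to\GW(k)$ to motivic invariants. The conductor formulas of Levine--Pepin Lehalleur--Srinivas (\cite{LPS}) and Azouri (\cite{Az}) show that correction terms separate these two kinds of invariant already for quasi-homogeneous isolated singularities. We know of no earlier result expressing $\DT(Z)$ in general as a sum of contributions of strata.

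We define an integral $\int_X\alpha\in\GW(k)$ for constructible functions $x\mapsto\alpha(x)\in\GW(k(x))$. It is additive in $X$ and satisfies $\int_X1=\chi_c(X)$. With it, we prove

\begin{thmintro}\label{int1}
Let $k$ be a field of characteristic zero and $Z$ a quasi-projective $k$-scheme with an oriented symmetric obstruction theory. There is a constructible function $z\mapsto\nu_Z(z)\in\GW(k(z))$, compatible with \'etale maps and having Behrend's function as its rank, such that
\[ \DT(Z)=\int_Z\nu_Z \]
whenever $Z$ is projective.
\end{thmintro}

The precise statement is Theorem~\ref{thm:main}. For the critical locus of a function $f$ on a smooth $n$-fold, Theorem~\ref{thm:crit} computes $\nu_Z$ from a log resolution. If all positive integers are squares in $k$, the answer is $\nu_Z(z)=(-1)^n(1-\chi_c(\Psi_{f,z}))$, where $\Psi_{f,z}$ is the motivic Milnor fibre (Corollary~\ref{cor:motivic}). Over $\Q$ this last formula is false.

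The proof has two main steps:
\begin{itemize}
\item We show that $\DT(Z)$ is the intersection number of the zero section of a cotangent bundle with a Chow--Witt cycle on a conic Lagrangian. That the support is Lagrangian is Behrend's theorem, and we follow the plan of his paper.
\item We show that such cycles correspond bijectively to constructible functions with values in $\GW$. The classical correspondence of Kashiwara and MacPherson (see \cite{Ken}) commutes with integration along fibres, and this property has no quadratic analogue in general (Remark~\ref{rem:fubini}). We use instead a limit of graphs of logarithmic forms. The limit depends on the residues of the form, but only modulo squares. It becomes invariant under blowing up once the residues are chosen to be squares whose sum is a square.
\end{itemize}
Limits of logarithmic graphs come from the open embedding theorems of Ginzburg (\cite{Gin}) and Schmid--Vilonen (\cite{SV}). The method of defining an invariant on good compactifications and then applying weak factorization is that of Bittner (\cite{Bit}) and Aluffi (\cite{Alu}).

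In Chapter~1, we recall Chow--Witt groups, introduce quadratic Lagrangian cycles and attach one to an oriented symmetric obstruction theory. In Chapter~2, we construct characteristic cycles and the integral. In Chapter~3, we prove Theorem~\ref{int1} and treat critical loci.

\chapter{Quadratic Lagrangian cycles}

\section{Preliminaries}

Throughout, $k$ is a field of characteristic zero and schemes are quasi-projective over $k$. All constructions commute with extension of $k$. Smooth schemes whose components have different dimensions are treated one component at a time.

\subsection{The Grothendieck--Witt sheaf}
Let $K$ be a field and $h=\qf{1}+\qf{-1}\in\GW(K)$. An element of $\GW(K)$ is determined by its rank and its image in $W(K)=\GW(K)/\mathbb{Z}h$. For $U$ smooth, $\GW(U)$ denotes the sections of the unramified Grothendieck--Witt sheaf. We use the following standard facts (see \cite{Mor}).
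\begin{enumerate}
\item[(G1)] Sections can be pulled back along morphisms and evaluated at field-valued points. For $U$ irreducible, $\GW(k(U))$ is the union of its subrings $\GW(U')$, with $U'\subset U$ dense and open. Pull-back to a vector bundle is bijective.
\item[(G2)] $\GW(\mathbb{G}_{m,K}^r)$ is spanned over $\GW(K)$ by the classes of monomials in the coordinates. So the value of a section at $v\in(K^\times)^r$ depends only on the square classes of the $v_i$.
\item[(G3)] Let $s\colon T\to\A^1$ be smooth, with zero fibre $T_0$. Locally on $T$, every element of $\GW(T\setminus T_0)$ is of the form $a+\qf{s}b$ with $a,b\in\GW(T)$. The rule $\spe(a+\qf{s}b)=(a+b)|_{T_0}$ defines a map $\spe\colon\GW(T\setminus T_0)\to\GW(T_0)$, and likewise a map $\GW(K((s)))\to\GW(K)$. These commute with pull-back along maps over $\A^1$, in particular along arcs $\Spec K[[s]]\to T$.
\end{enumerate}

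The quadratic Euler characteristic is a ring homomorphism $\chi_c\colon K_0(\Var_k)\to\GW(k)$ with $\chi_c(\A^1)=\qf{-1}$ (\cite{AB}). For $Y$ smooth and projective, $\chi_c(Y)$ is the degree of the Euler class $e(T_Y)$ (\cite{LR}). It is the trace form if $\dim Y=0$ and a multiple of $h$ if $\dim Y$ is odd. For $k=\R$, the signature of $\chi_c(X)$ is the compactly supported Euler characteristic of $X(\R)$ (see \cite{LevAsp}).

\subsection{Chow--Witt groups}
For a scheme $X$ and a virtual vector bundle $v$ of rank $d$, let $A(X,v)$ be the Chow--Witt group of $d$-dimensional cycles twisted by $\det v$. It is the homology of the Rost--Schmid complex at the term
\[ \bigoplus_{\dim x=d}\GW\big(k(x),\det\Omega_{k(x)/k}\otimes\det v\big), \]
and it is unchanged when $\det v$ is multiplied by the square of a line bundle. We omit pull-backs of twists from the notation. We need the following properties (see \cite{Fas}, \cite{DJK}).
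\begin{enumerate}
\item[(A1)] There are proper push-forwards, and refined Gysin maps $f^!$ for local complete intersection morphisms $f$, which add the virtual tangent bundle of $f$ to the twist. They are functorial and commute with each other. Pull-back along an affine bundle is bijective. We have $A(\Spec k,0)=\GW(k)$, and push-forward along a finite \'etale map is the transfer $\Tr$ defined by the trace.
\item[(A2)] If $\dim X\le d$, an element of $A(X,v)$ is determined by its coefficients at the generic points of dimension $d$, and such elements glue in the Zariski topology. If $X$ is smooth of dimension $d$, then $A(X,v)$ is the group of sections of a twist of the sheaf $\GW$, and there is a fundamental class $[X]\in A(X,T_X)$.
\item[(A3)] For $s\colon X\to\A^1$ with zero fibre $X_0$, there is a specialization map $\spe\colon A(X\setminus X_0,v+1)\to A(X_0,v)$, commuting with the maps of (A1).
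\end{enumerate}
The map in (A3) is a boundary map composed with multiplication by a symbol of degree one on $\Gm$. We normalize it to agree with (G3) for $X=\A^1$. With this normalization, specialization to the normal bundle of a smooth subvariety preserves fundamental classes.

\section{Lagrangian cycles}

\subsection{Graphs and direct images}
Let $M$ be smooth of dimension $n$. We write $\Omega_M$ for the cotangent bundle as a twist and $T^*M$ for its total space. An \emph{isotropic cone} is a closed subset $\Lambda\subset T^*M$, stable under scaling, such that the Liouville form vanishes on every smooth locally closed subvariety of $\Lambda$. Then $\dim\Lambda\le n$, and the components of dimension $n$ are closures of conormal bundles $T^*_SM$ (\cite{Ken}).

\begin{dfn}
The group of \emph{quadratic Lagrangian cycles} is $\Lag(M)=\bigcup_\Lambda A(\Lambda,\Omega_M)$, the union being over all isotropic cones.
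\end{dfn}

By (A2), equalities in $\Lag(M)$ can be checked locally on $M$. Note that $\Lag(\Spec k)=\GW(k)$.

Since $\det T_M$ and $\det\Omega_M$ differ by a square, the class $[M]$ gives a class $o_M\in A(M,\Omega_M)$. We view $1$-forms $\beta,\gamma$ as sections $M\to T^*M$, and fix the sign in this identification, once for each $n$, by the following rule: at a nondegenerate rational zero $x$ of $\gamma-\beta$,
\begin{equation}\label{eq:norm}
(\beta^!\gamma_*o_M)_x=\qf{J(\gamma-\beta)(x)}.
\end{equation}
Here $J$ is the Jacobian determinant in \'etale coordinates, which is well defined up to squares. Put $\Gamma(\gamma)=(-1)^n\gamma_*o_M$.

A proper morphism $g\colon Y\to M$ of smooth schemes gives maps
\[ T^*Y\xleftarrow{\ dg\ }Y\times_MT^*M\xrightarrow{\ \mathrm{pr}\ }T^*M. \]
The virtual tangent bundle of $dg$ is $\Omega_M-\Omega_Y$. For any closed $\Lambda\subset T^*Y$ we therefore get
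\[ g_*=\mathrm{pr}_*\circ(dg)^!\colon A(\Lambda,\Omega_Y)\to A(\mathrm{pr}(dg^{-1}\Lambda),\Omega_M). \]
The same formula applies to families over $\Gm$ or $\A^1$.

\begin{lem}\label{lem:push}
1. The map $g_*$ sends $\Lag(Y)$ to $\Lag(M)$. It is functorial and commutes with \'etale base change on $M$.

2. For a $1$-form $\beta$ on $M$ we have $\beta^!\circ g_*=g_*\circ(g^*\beta)^!$. In particular, $g_*=\deg\circ\,0^!$ if $M=\Spec k$.

3. The map $g_*$ commutes with specialization, and with translation by $1$-forms pulled back from $M$.
\end{lem}

\begin{proof}
The two Liouville forms have the same pull-back to $Y\times_MT^*M$. By generic smoothness, $\mathrm{pr}(dg^{-1}\Lambda)$ is therefore an isotropic cone if $\Lambda$ is. For a second map $g'\colon M\to M'$, the map $d(g'g)$ is the base change of $dg'$ to $Y$, followed by $dg$. Also, $g^*\beta$ is the base change of $\beta$ to $Y$, followed by $dg$. All the assertions now follow from (A1) and (A3).
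\end{proof}

\subsection{Indices}
Let $S\subset M$ be smooth, irreducible and locally closed. Choose \'etale coordinates $t_1,\dots,t_r,y_1,\dots,y_{n-r}$ at its generic point with $S=\{t=0\}$. Let $K$ be the function field of $T^*_SM$. After extending scalars to $K$, the generic point of $T^*_SM$ becomes a rational point $p=\sum\xi_i\,dt_i$ lying over a point $x\in S(K)$. The graph of the \emph{test form}
\begin{equation}\label{eq:test}
\beta=\sum_i\xi_i\,dt_i-\sum_j(y_j-y_j(x))\,dy_j
\end{equation}
meets $T^*_SM$ transversally at $p$. For $c\in\Lag(M)$ we define
\[ \ind_S(c)=(\beta^!c)_x\in\GW(K). \]
This is the coefficient of $c$ along $T^*_SM$, read in a trivialization of the twist which depends only on the coordinates. Hence \emph{two cycles are equal if they have the same index along every $S$}. By Lemma~\ref{lem:push}(2), the index of a cycle pushed forward from a coordinate subspace $\{t_i=0,\ i\in J\}$ can be computed inside that subspace.

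Let $U\subset M$ be open, $\alpha\in\GW(U)$, and let $\gamma_s$ ($s\in\Gm$) be a family of $1$-forms on $U$. Suppose that the union $G$ of their graphs is closed in $T^*M\times\Gm$, and that the fibre at $s=0$ of its closure $\overline G\subset T^*M\times\A^1$ lies in an isotropic cone. Specialization gives a cycle
\[ \lim\alpha\,\Gamma(\gamma_s)\in\Lag(M). \]

\begin{lem}\label{lem:limit}
Let $z$ run over the closed points of $U_{K((s))}$ at which $\gamma_s-\beta$ vanishes and which tend to $x$ as $s\to0$. If these zeros are nondegenerate, then
\[ \ind_S\big(\lim\alpha\,\Gamma(\gamma_s)\big)=(-1)^n\spe\sum_z\Tr_{z/K((s))}\big(\alpha(z)\qf{J(\gamma_s-\beta)(z)}\big). \]
\end{lem}

\begin{proof}
The set $\beta^{-1}(\overline G)$ is quasi-finite over $\A^1_K$ at $(x,0)$. Its henselization at this point is thus finite over the henselization of $\A^1_K$ at $0$, and the $z$ are the points of its generic fibre. Specialization commutes with $\beta^!$ and with this finite push-forward. Now apply \eqref{eq:norm} at each $z$.
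\end{proof}

\section{Virtual classes}

We recall Levine's virtual class (\cite{LevCone}) with Chow--Witt coefficients, in the form parallel to \cite{BF}. Let $\mathfrak c$ be the intrinsic normal cone of a scheme $Z$. If $Z$ is closed in a smooth scheme $M$, specializing $[M\times\Gm]$ in the deformation to the normal cone gives $[C_{Z/M}]\in A(C_{Z/M},T_M)$. Let $q\colon T\to\mathfrak c$ be a smooth morphism from a scheme. Then $T\times_{\mathfrak c}C_{Z/M}$ is an affine bundle over $T$ and is smooth over $C_{Z/M}$. So there is a unique class
\[ [T]_q\in A(T,T_q) \]
having the same pull-back to it as $[C_{Z/M}]$. These classes commute with smooth pull-back. They do not depend on $M$: two embeddings are dominated by their product, and the resulting maps of deformation spaces are smooth.

A perfect obstruction theory $E\to L_Z$ embeds $\mathfrak c$ in $\mathfrak E=h^1/h^0(E^\vee)$. Write $E^\vee=[E_0\to E_1]$ with $E_0,E_1$ vector bundles, and $v=E_0-E_1$. The cone $C(E)=\mathfrak c\times_{\mathfrak E}E_1$ is smooth over $\mathfrak c$, and the virtual class is
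\[ [Z]^{\vir}=0_{E_1}^![C(E)]\in A(Z,v). \]
The obstruction theory is \emph{symmetric} if it is equipped with a symmetric isomorphism $E^\vee[1]\cong E$ (\cite{Beh}). Then $v$ has rank zero and $h^1(E^\vee)\cong\Omega_Z$. An \emph{orientation} is an isomorphism of $\det v$ with the square of a line bundle. It removes $v$ from all twists, and for $Z$ projective we set
\[ \DT(Z)=\deg[Z]^{\vir}\in\GW(k). \]

Let the theory be symmetric and let $Z$ be closed in a smooth scheme $M$. Put $\Omega=\Omega_M|_Z$, so that we have a surjection $\Omega\to h^1(E^\vee)$. Over an affine scheme, a map from a vector bundle to $h^1(E^\vee)$ lifts uniquely to a map to $E^\vee[1]$ in the derived category. Locally we thus get a smooth morphism $\lambda\colon\Omega\to\mathfrak E$, unique up to $2$-isomorphism. The cones $\lambda^{-1}(\mathfrak c)$ glue to the \emph{obstruction cone} $C\subset T^*M$.

\begin{thm}[{\cite[Proposition 2.2 and Theorem 4.9]{Beh}}]\label{thm:beh}
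The irreducible components of $C$ are conic Lagrangian subvarieties of $T^*M$.
\end{thm}

Behrend works over $\mathbb{C}$. The general case follows, since the data descend to a finitely generated field.

\begin{prop}\label{prop:cone}
An orientation determines a cycle $[C]\in A(C,\Omega_M)\subset\Lag(M)$ such that
\begin{enumerate}
\item $0^![C]=[Z]^{\vir}$;
\item $[C]$ commutes with \'etale base change on $M$;
\item for a closed embedding $i\colon M\to M'$ of smooth schemes, the cycle attached to $Z\subset M'$ is $i_*[C]$.
\end{enumerate}
\end{prop}

\begin{proof}
By Jouanolou's trick there is an affine bundle $\rho\colon Z'\to Z$ with $Z'$ affine. Over $Z'$ the lift $\lambda$ exists globally. It makes $C\times_ZZ'$ smooth over $\mathfrak c$, with virtual tangent bundle $\Omega+v+T_\rho$. By homotopy invariance, the class of $C\times_ZZ'$ descends uniquely to $A(C,\Omega+v)$, and the orientation identifies this group with $A(C,\Omega)$. A $2$-automorphism of $\lambda$ acts unipotently on the relative tangent bundle, so it does not affect the twist. Two choices of $Z'$ are compared on their fibre product. This defines $[C]$, which lies in $\Lag(M)$ by Theorem~\ref{thm:beh}.

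Properties (2) and (3) follow from compatibility with smooth pull-back, because $i_*$ is pull-back along $\Omega_{M'}|_Z\to\Omega$. For (1) we may pull back to $Z'$. There $\lambda$ comes from a map $\Omega\to E_1$, and $\Omega\oplus E_0$ maps onto both $\Omega$ and $E_1$. The two resulting maps to $\mathfrak E$ are $2$-isomorphic, so $[C]$ and $[C(E)]$ have the same pull-back to $\Omega\oplus E_0$. Intersecting it with the zero section gives (1).
\end{proof}

\chapter{Euler calculus for quadratic forms}

\section{Logarithmic cycles}

A \emph{good pair} $(Y,D)$ is a smooth scheme $Y$, say of dimension $n$, with a strict normal crossings divisor $D=\sum D_i$. Its \emph{strata} are the connected components of the sets $D_I^\circ=\bigcap_{i\in I}D_i\setminus\bigcup_{i\notin I}D_i$. Let $U=Y\setminus D$ and $\alpha\in\GW(U)$.

At the generic point of a stratum $S$ we always use coordinates with $D=\{t_1\cdots t_r=0\}$ and $S=\{t=0\}$. Near this point, the scheme
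\[ T=\{t_1=sv_1,\dots,t_r=sv_r\}\subset Y\times\A^1\times\Gm^r \]
is smooth over $\A^1$, with $T_0=S\times\Gm^r$, and $T\setminus T_0$ maps to $U$. By (G3), $\alpha$ specializes to a section on $T_0$. We write $\alpha_S(v)$ for its value at $(x,v)$, with $x\in S(K)$ as in \eqref{eq:test}.

\begin{lem}\label{lem:log}
Let $f$ be a regular function on $Y$ with divisor $\sum m_iD_i$, where all $m_i>0$. Then
\[ L_f(\alpha)=\lim\alpha\,\Gamma(-s\,df/f) \]
is defined, and is supported on the conormal bundles of the strata. For a stratum $S=\{t_1=\dots=t_r=0\}$,
\begin{equation}\label{eq:log}
\ind_SL_f(\alpha)=(-1)^n\qf{m_1\cdots m_r}\,\alpha_S(-m_1/\xi_1,\dots,-m_r/\xi_r).
\end{equation}
\end{lem}

\begin{proof}
Near any point of $S$, write $f=u\prod t_i^{m_i}$ with $u$ a unit. A covector $\sum a_i\,dt_i+\sum b_j\,dy_j$ lies on the graph of $-s\,df/f$ exactly when
\[ t_i\,(a_i+s\,\partial_{t_i}\log u)=-sm_i,\qquad b_j=-s\,\partial_{y_j}\log u . \]
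For $s\ne0$ these equations force $t_i\neq0$, so the union of the graphs is closed. For $s=0$ they become $t_ia_i=b_j=0$, which gives the statement on supports.

Now substitute the coefficients of the test form \eqref{eq:test}. By the implicit function theorem there is exactly one solution $z$ tending to $x$. It is rational over $K((s))$, with $t_i=-sm_i/\xi_i+O(s^2)$. Up to terms which are $O(s)$, the Jacobian matrix of $-s\,df/f-\beta$ at $z$ is diagonal, with entries $sm_i/t_i^2$ for the $t_i$ and $1$ for the $y_j$. Its determinant is thus $s^rm_1\cdots m_r$ times a square. The arc $z$ lifts to $T$ with $v_i(0)=-m_i/\xi_i$. So \eqref{eq:log} follows from Lemma~\ref{lem:limit} and (G3).
\end{proof}

By \eqref{eq:log} and (G2), the cycle $L_f(\alpha)$ depends only on the classes of the $m_i$ in $k^\times/k^{\times2}$. The cycles given by local reduced equations of $D$ therefore glue to a cycle $L(Y,D,\alpha)\in\Lag(Y)$, and
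\begin{equation}\label{eq:squares}
L_f(\alpha)=L(Y,D,\alpha)\quad\text{whenever all the $m_i$ are squares in $k$.}
\end{equation}

\begin{lem}\label{lem:etale}
Let $(Y',D')$ be another good pair, with $U'=Y'\setminus D'$. Let $g\colon Y'\to Y$ be proper, with $U'=g^{-1}(U)$ finite \'etale over $U$. For $f$ as above and $\alpha'\in\GW(U')$ we have $g_*L_{fg}(\alpha')=L_f(\Tr\alpha')$.
\end{lem}

\begin{proof}
For $s\ne0$ the graphs lie over $U'$ and $U$, and $g_*$ takes $\alpha'\,\Gamma(-s\,g^*(df/f))$ to $(\Tr\alpha')\,\Gamma(-s\,df/f)$. Specialize, using Lemma~\ref{lem:push}(3).
\end{proof}

\begin{prop}\label{prop:blowup}
Let $g\colon Y'\to Y$ be the blow-up of a smooth irreducible centre $B\subset D$ having normal crossings with $D$, and let $D'=g^{-1}(D)_{\mathrm{red}}$. Then $g_*L(Y',D',\alpha)=L(Y,D,\alpha)$.
\end{prop}

\begin{proof}
The statement is local on $Y$, so we may assume that each $D_i$ has an equation $t_i$. Let $D_1,\dots,D_r$ be the components containing $B$, so that $r\ge1$. There are positive integers with
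\[ a_1^2+\dots+a_r^2=b^2. \]
Indeed, this is trivial for $r=1$, and a solution $(a_1,\dots,a_r;b)$ gives the solution $(3a_1,\dots,3a_r,4b;5b)$ for $r+1$. Put
\[ f=\prod_{i\le r}t_i^{a_i^2}\prod_{i>r}t_i . \]
Then $fg$ has multiplicity $b^2$ along the exceptional divisor, so all the multiplicities of $f$ and of $fg$ are squares. The result follows from \eqref{eq:squares} and Lemma~\ref{lem:etale}.
\end{proof}

\begin{lem}\label{lem:divisor}
Let $i\colon H\to Y$ be a smooth divisor such that $(Y,D+H)$ is a good pair, and let $\alpha\in\GW(Y\setminus D)$. Then
\[ L(Y,D,\alpha)=L(Y,D+H,\alpha)+i_*L(H,D\cap H,\alpha|_H). \]
\end{lem}

\begin{proof}
We compare indices along a stratum $S$ of $D+H$. If $S\not\subset H$, the first two terms have the same index and the third has index zero.

Suppose $S\subset H=\{t_1=0\}$. The left side has index zero. Since $\alpha$ is defined along $H\setminus D$, we may allow $v_1=0$ in the definition of $T$. Thus $\alpha_S$ extends to $S\times\A^1\times\Gm^{r-1}$, and is independent of $v_1$ by (G1). Setting $v_1=0$ and using (G3) gives $\alpha_S=(\alpha|_H)_S$. By \eqref{eq:log}, the indices of the two terms on the right are this common value multiplied by $(-1)^n$ and $(-1)^{n-1}$, so they cancel.
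\end{proof}

\section{Characteristic cycles}

Let $U\to M$ be any morphism of smooth schemes and $\alpha\in\GW(U)$. By resolution of singularities there are a good pair $(Y,D)$ with $Y\setminus D=U$ and a projective morphism $g\colon Y\to M$ extending the given one.

\begin{dfn}
The \emph{characteristic cycle} of $(U,\alpha)$ is $\CC_M(U,\alpha)=g_*L(Y,D,\alpha)$.
\end{dfn}

\begin{prop}\label{prop:cc}
1. The cycle $\CC_M(U,\alpha)$ is independent of $(Y,D)$. It is $\GW(k)$-linear in $\alpha$, and commutes with proper push-forward and \'etale base change on $M$.

2. If $U$ is partitioned into smooth locally closed subvarieties $U_j$, then $\CC_M(U,\alpha)=\sum_j\CC_M(U_j,\alpha|_{U_j})$.
\end{prop}

\begin{proof}
(1): By weak factorization (\cite[Theorem 0.3.1]{AKMW}, \cite{AT}), two choices of $(Y,D)$ are joined by a chain of blow-ups and blow-downs over $M$, whose centres are smooth, lie in the boundary and have normal crossings with it. Independence follows from Proposition~\ref{prop:blowup} and Lemma~\ref{lem:push}. The other assertions are then clear.

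(2): We omit $\alpha$ from the notation, and first show that
\begin{equation}\label{eq:add}
\CC_M(U)=\CC_M(U\setminus V)+\CC_M(V)
\end{equation}
for $V\subset U$ smooth and closed. If $V$ is a divisor, choose $Y$ so that $(Y,D+\overline V)$ is a good pair and push forward Lemma~\ref{lem:divisor}.

In general we may assume that $V$ is irreducible, and choose $Y$ so that $\overline V$ is smooth. By (1) it suffices to take $M=Y$ and to work locally on $Y$. We may then find $Y=H_0\supset H_1\supset\dots\supset H_c=\overline V$, each a smooth divisor in the one before. By the case of divisors, $\CC_Y(U)-\CC_Y(V)$ and $\CC_Y(U\setminus V)$ both equal $\sum_{j<c}\CC_Y(U\cap H_j\setminus H_{j+1})$. This proves \eqref{eq:add}.

Finally, choose a filtration of $U$ by closed subsets such that each successive difference is smooth and lies in one $U_j$. Applying \eqref{eq:add} repeatedly to $U$ and to each $U_j$ shows that both sides of (2) are the sum over these differences.
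\end{proof}

\begin{dfn}
A \emph{constructible function} on a scheme $X$ is a family $\alpha(x)\in\GW(k(x))$, $x\in X$, for which $X$ has a finite partition into smooth locally closed subvarieties $U_j$ such that $\alpha|_{U_j}$ comes from $\GW(U_j)$. For a morphism from $X$ to a smooth scheme $M$, we put $\CC_M(\alpha)=\sum_j\CC_M(U_j,\alpha|_{U_j})$.
\end{dfn}

By Proposition~\ref{prop:cc}, this does not depend on the partition. Taking $\alpha=1$ also gives a homomorphism $\CC_M\colon K_0(\Var_M)\to\Lag(M)$.

\begin{thm}\label{thm:iso}
For $M$ smooth, $\CC_M$ is an isomorphism from the group of constructible functions on $M$ onto $\Lag(M)$.
\end{thm}

\begin{proof}
Let $i\colon S\to M$ be smooth, irreducible and locally closed, and let $\alpha\in\GW(S)$. The cycle $\CC_M(S,\alpha)$ is supported over $\overline S$, and away from $\overline S\setminus S$ it equals $i_*(\alpha\,\Gamma(0))$. Its index along $S$ is $(-1)^{\dim S}\alpha(x)$.

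Given a nonzero function, choose a partition with irreducible pieces, and a piece $S$ of largest dimension on which the function is nonzero. No other piece contributes to the index along $S$. This index is nonzero, because $K$ is purely transcendental over $k(S)$. So $\CC_M$ is injective.

Now let $c\in\Lag(M)$ be supported over a closed set $F\subset M$. Choose a smooth irreducible open subset $S$ of $F$, so small that the only component of $c$ meeting $T^*M|_S$ can be $T^*_SM$. By (A2), the restriction of $c$ is $i_*\Gamma(0)$ multiplied by an element of $\GW(T^*_SM)$. By (G1), this element comes from some $\alpha\in\GW(S)$. Then $c-\CC_M(S,\alpha)$ is supported over $F\setminus S$, and surjectivity follows by noetherian induction.
\end{proof}

\section{The integral}

\begin{dfn}
For a constructible function $\alpha$ on $X$, put $\int_X\alpha=\CC_{\Spec k}(\alpha)\in\GW(k)$.
\end{dfn}

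The integral is $\GW(k)$-linear in $\alpha$ and additive for partitions of $X$. On a closed point it is the transfer.

\begin{prop}\label{prop:int}
1. For $M$ smooth and projective, $\int_M\alpha=\deg0^!\CC_M(\alpha)$.

2. For every $X$, we have $\int_X1=\chi_c(X)$.
\end{prop}

\begin{proof}
Part (1) follows from Proposition~\ref{prop:cc}(1) and Lemma~\ref{lem:push}(2).

For (2), additivity and resolution reduce us to a smooth projective $Y$ of dimension $n$. Then $\int_Y1$ is $(-1)^n$ times the degree of $e(\Omega_Y)$. Levine proved that $e(V^\vee)=(-1)^{\operatorname{rk}V}e(V)$ after identifying the twists (\cite{LevAsp}). Hence
\[ \int_Y1=\qf{\sigma_n}\chi_c(Y), \]
where $\sigma_n=\pm1$ depends only on $n$ and allows for our choice of sign in $o_Y$. The factor $\qf{\sigma_n}$ has no effect when $\chi_c(Y)$ is a multiple of $h$. This settles the case of odd $n$, and the case $Y=(\PP^1)^n$. By additivity and induction on $n$, (2) then holds for $\A^n$, and so for $\PP^n$. For even $n$ the Witt class of $\chi_c(\PP^n)$ is $1$, so $\qf{\sigma_n}=1$.
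\end{proof}

\begin{rem}\label{rem:fubini}
The integral does not satisfy Fubini's theorem, and no $\GW(k)$-linear integral with property (2) can do so in general. The fibres of the map $x\mapsto x^3$ of $\Gm$ all have Euler characteristic $\qf{3}+h$, and $\chi_c(\Gm)=\qf{-1}-1$. The product of these is $\qf{-3}-\qf{3}$. It differs from $\chi_c(\Gm)$ over $\Q$, since $3$ is not a sum of two squares.
\end{rem}

The failure is caused by square classes of multiplicities, as the next result shows. For $a\in K_0(\Var_M)$, let $\chi_a(x)=\chi_c(a_x)\in\GW(k(x))$.

\begin{prop}\label{prop:fubini}
Suppose that all positive integers are squares in $k$, and let $M$ be smooth. Then $\chi_a$ is constructible and $\CC_M(a)=\CC_M(\chi_a)$. Every constructible function on $M$ is of the form $\chi_a$.
\end{prop}

\begin{proof}
Now \eqref{eq:squares} holds for every $f$. Let $U\subset M$ be smooth and locally closed and let $U'\to U$ be finite \'etale. Choosing compatible compactifications, Lemma~\ref{lem:etale} gives $\CC_M(U',1)=\CC_M(U,\Tr1)$. The double cover $U(\sqrt u)$ has $\Tr1=1+\qf{u}$. By (G1) and noetherian induction, every constructible function $\alpha$ therefore admits a class $b\in K_0(\Var_M)$ with
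\begin{equation}\label{eq:b}
\chi_b=\alpha,\qquad\CC_M(b)=\CC_M(\alpha).
\end{equation}
By Theorem~\ref{thm:iso}, we may take $\alpha$ with $\CC_M(\alpha)=\CC_M(a)$. Replacing $a$ by $a-b$, it remains to show that $\CC_M(a)=0$ implies $\chi_a(x)=0$ for all $x$. We may assume that $M$ is affine and, after extending scalars, that $x$ is rational.

Let $t$ be a regular function on $M$. By resolution, $a=\sum_jN_j[g_j\colon Y_j\to M]$, where $Y_j$ is smooth and irreducible, $g_j$ is projective, and $tg_j$ either vanishes identically or has a divisor with strict normal crossings support. Consider the indices $j$ of the second kind. The family $g_{j*}\Gamma(-s\,g_j^*(dt/t))$ is supported on a closed subset of $T^*M\times\Gm$ lying over $\{t\ne0\}$, and there it is the translate of $g_{j*}\Gamma(0)$ by $-s\,dt/t$. The sum of these families with coefficients $N_j$ is therefore a translate of $\CC_M(a)|_{t\ne0}$, and is zero. Specializing and using \eqref{eq:squares}, we get $\CC_M(a|_{t\ne0})=0$. Hence $\CC_M(a|_{t=0})=0$.

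Repeating this with functions cutting out $x$ gives $\CC_M(a_x)=0$. By Proposition~\ref{prop:int}(2), this is the characteristic cycle of the function supported at $x$ with value $\chi_c(a_x)$. So $\chi_c(a_x)=0$.
\end{proof}

\chapter{The quadratic Behrend function}

\section{Main Theorem}

\begin{thm}\label{thm:main}
Let $Z$ be a quasi-projective $k$-scheme with an oriented symmetric obstruction theory. There is a unique constructible function $\nu_Z$ on $Z$ such that $\CC_M(\nu_Z)=[C]$ for every closed embedding of $Z$ in a smooth scheme $M$. Moreover:
\begin{enumerate}
\item $\nu_Z$ commutes with extension of $k$ and with pull-back along \'etale maps $Z'\to Z$, where $Z'$ carries the induced oriented obstruction theory;
\item the rank of $\nu_Z$ is Behrend's function;
\item if $Z$ is projective, then $\DT(Z)=\int_Z\nu_Z$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose an embedding $Z\subset M$. By Theorem~\ref{thm:iso}, the cycle $[C]$ of Proposition~\ref{prop:cone} is $\CC_M(\nu)$ for a unique function $\nu$ on $M$. Restricting to $M\setminus Z$ shows that $\nu$ is supported on $Z$.

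By Propositions~\ref{prop:cone} and \ref{prop:cc}, the function $\nu$ commutes with \'etale base change on $M$, and is unchanged when $M$ is embedded as a closed subscheme of a larger smooth scheme. To compare two embeddings, we may thus assume that $Z$ is affine and that the ambient schemes are $\A^a$ and $\A^b$. The two resulting embeddings in $\A^{a+b}$ differ by an automorphism of $\A^{a+b}$. So $\nu=\nu_Z$ is independent of $M$. An \'etale map to $Z$ is locally the restriction of an \'etale map to $M$, which gives (1).

By \eqref{eq:log}, the rank of $L(Y,D,\alpha)$ is the classical characteristic cycle of $(\operatorname{rk}\alpha)1_U$, normalized so that a smooth closed subvariety $S$ has cycle $(-1)^{\dim S}[T^*_SY]$. Classical characteristic cycles commute with proper push-forward (\cite{Ken}). So the classical characteristic cycle of $\operatorname{rk}\nu_Z$ is the fundamental cycle of $C$. This characterizes Behrend's function (\cite[\S4]{Beh}) and proves (2).

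If $Z$ is projective, take for $M$ a projective space. By Propositions~\ref{prop:cone}(1) and \ref{prop:int}(1),
\[ \DT(Z)=\deg0^![C]=\deg0^!\CC_M(\nu_Z)=\int_Z\nu_Z.\qedhere \]
\end{proof}

\begin{cor}
Let $Z=\coprod Z_j$ and $Z'=\coprod Z'_j$ be finite partitions of two projective schemes with oriented symmetric obstruction theories into locally closed subsets. Suppose that for each $j$ there is an isomorphism between open neighbourhoods of $Z_j$ and $Z'_j$, which carries $Z_j$ onto $Z'_j$ and respects the oriented symmetric obstruction theories. Then $\DT(Z)=\DT(Z')$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}(1), the integrals over $Z_j$ and $Z'_j$ agree. Sum over $j$.
\end{proof}

\begin{cor}
For $k=\R$ and $Z$ projective, the signature of $\DT(Z)$ is the compactly supported Euler characteristic of $Z(\R)$ weighted by the signature of $\nu_Z$.
\end{cor}

\begin{proof}
Take $b$ as in \eqref{eq:b} for $\alpha=\nu_Z$, with $M$ a projective space. Then $\DT(Z)=\chi_c(b)$. Its signature is the Euler characteristic of the real points of $b$, which can be computed along the fibres over $M(\R)$.
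\end{proof}

\section{Critical loci}

Let $X$ be smooth and irreducible of dimension $n$, and let $Z$ be the critical scheme of a non-constant function $f$. It has a symmetric obstruction theory with $E^\vee=[T_X|_Z\to\Omega_X|_Z]$, the Hessian complex. We orient it by the identification of twists used to define $o_X$. The deformation to the normal cone of $Z$ is the closure of the union of the graphs of $df/s$, so
\begin{equation}\label{eq:critcone}
[C]=(-1)^n\lim\Gamma(df/s).
\end{equation}
At an isolated rational critical point, $\nu_Z$ is therefore the local Euler number of $df$, that is, the $\A^1$-Milnor number of Kass and Wickelgren (\cite{KW}, \cite{BW}).

Working near one critical value, we assume that $Z\subset X_0=f^{-1}(0)$ as sets. Let $g\colon Y\to X$ be a projective log resolution of $X_0$ which is an isomorphism over $X\setminus Z$, and let $\sum m_iE_i$ be the divisor of $fg$. For a set $I$ of indices, put $m^I=\prod_{i\in I}m_i$ and
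\[ P(I)=\sum_{J\subset I,\ |J|\text{ even}}\qf{m^J},\qquad Q(I)=\sum_{J\subset I,\ |J|\text{ odd}}\qf{m^J}. \]
Near a point of $E_I^\circ$ we have $fg=u_I\prod_{i\in I}t_i^{m_i}$ with $u_I$ a unit. If all these $m_i$ are even, then $u_I$ is well defined up to squares. For $I\neq\emptyset$, let $\psi_I\in\GW(E_I^\circ)$ be the section with Witt class
\[ \begin{cases}P(I)+\qf{u_I}\,Q(I)&\text{if $m_i$ is even for all $i\in I$,}\\ P(I)&\text{otherwise,}\end{cases} \]
and with rank $m_i$ if $I=\{i\}$ and rank $0$ if $|I|\ge2$.

\begin{thm}\label{thm:crit}
We have
\[ \CC_X(\nu_Z)=(-1)^n\Big(\CC_X(1_{X_0})-\sum_{I\ne\emptyset}\CC_X(E_I^\circ,\psi_I)\Big). \]
If $Z$ is projective, then
\[ \DT(Z)=(-1)^n\Big(\chi_c(Z)-\sum_{I\ne\emptyset}\int_{E_I^\circ\cap g^{-1}(Z)}\psi_I\Big). \]
\end{thm}

To prove the theorem, we first treat the monomial function $F=fg$.

\begin{lem}\label{lem:monomial}
In $\Lag(Y)$ we have $\lim\Gamma(dF/s)=\sum_{J\ne\emptyset}\CC_Y(E_J^\circ,1-\psi_J)$.
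\end{lem}

\begin{proof}
The function $F$ has no critical points outside $\bigcup E_i$. Near a point of $E_I^\circ$, write $F=u\prod_{i\in I}t_i^{m_i}$ and $w=F/s$. The coefficients $a_i,b_j$ of $dF/s$ satisfy
\begin{equation}\label{eq:mono}
t_ia_i=w\,(m_i+t_i\,\partial_{t_i}\log u),\qquad b_j=w\,\partial_{y_j}\log u .
\end{equation}
At a limit covector over $E_I^\circ$ we therefore have $w=0$ and $b_j=0$. So both sides are supported on the conormal bundles of the strata contained in $\bigcup E_i$. We compare their indices along a component of $E_I^\circ$, dropping a common factor $(-1)^n$. Put
\[ r=|I|,\qquad N=\sum_{i\in I}m_i,\qquad e=N-1,\qquad a=u(x)\prod_{i\in I}(m_i/\xi_i)^{m_i}. \]
We write $[\,\cdot\,]$ for $1$ or $0$ according as the enclosed condition holds or not. We claim that both indices have rank $e$ and Witt class
\begin{equation}\label{eq:target}
\qf{m^I}\big(-[r\text{ even}]+(-1)^N[r+N\text{ odd}]\,\qf{a}\big).
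\end{equation}

\emph{The left side.} Substitute the test form in \eqref{eq:mono}. The solutions near $x$ are power series $t_i=(m_i/\xi_i)\,w\,(1+O(w))$, $y=y(x)+O(w)$, and the condition $w=F/s$ becomes $s=aw^e(1+O(w))$. If $e=0$, no zero tends to $x$, and \eqref{eq:target} vanishes as well. Otherwise there is a single closed point $z$, with residue field $K((w))$ of degree $e$. After multiplying $w$ by a square of the form $1+O(w)$, we have $s=aw^e$.

In the Jacobian matrix of $dF/s-\beta$ at $z$, the block of the $t_i$ has entries
\[ w\,(m_im_l-\delta_{il}m_i+O(w))/(t_it_l), \]
the mixed entries are $O(1)$, and the block of the $y_j$ is $1+O(w)$. We have $\det(m_im_l-\delta_{il}m_i)=(-1)^{r-1}e\,m^I$. So the first block is $w^{-1}$ times an invertible matrix, and $J$ equals $(-1)^{r-1}e\,m^Iw^r$ up to a square.

In the basis $1,w,\dots,w^{e-1}$, the form $\Tr\qf{ew^r}$ pairs $w^j$ with $w^l$ only if $e$ divides $r+j+l$, with value $e^2(s/a)^{(r+j+l)/e}$. Its Witt class is thus the sum of the classes $\qf{(sa)^{(r+2j)/e}}$ over those $j$ for which $e$ divides $r+2j$. After specialization this is
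\[ \qf{a^r}\ \ (e\text{ odd}),\qquad 1+\qf{a}\ \ (e,r\text{ even}),\qquad 0\ \ (e\text{ even},\ r\text{ odd}). \]
Multiplying by $(-1)^{r-1}\qf{m^I}$ gives \eqref{eq:target} in each case. By Lemma~\ref{lem:limit}, this proves the claim for the left side.

\emph{The right side.} By \eqref{eq:log}, applied inside $\bigcap_{i\in J}E_i$, the index is
\[ \sum_{\emptyset\ne J\subset I}(-1)^{|J|}(1-\psi_J), \]
where $\psi_J$ is evaluated at $t_i=-1/\xi_i$ for $i\in I\setminus J$. Its rank is $-1+N=e$. Let $I_0\subset I$ be the set of indices with $m_i$ even. For every $J\subset I_0$, the unit $u_J$ evaluates to $b=u(x)\prod_{i\in I\setminus I_0}(-\xi_i)$ up to a square. We may include $J=\emptyset$ in the sum, since $P(\emptyset)=1$ and $Q(\emptyset)=0$. By inclusion--exclusion, the Witt class is
\[ -\sum_{J\subset I}(-1)^{|J|}P(J)-\qf{b}\sum_{J\subset I_0}(-1)^{|J|}Q(J)=-[r\text{ even}]\qf{m^I}+[\,|I_0|\text{ odd}]\qf{b\,m^{I_0}}. \]
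Finally $|I_0|\equiv r+N\pmod2$, and $b\,m^{I_0}$ equals $(-1)^Na\,m^I$ up to a square. This is \eqref{eq:target}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
For $c\in\Lag(X)$, let $\Phi_f(c)$ be the specialization of the family of translates of $c$ by $df/s$. It is a cycle on a closed subset of $T^*X$ of dimension at most $n$, and is additive in $c$. By Lemma~\ref{lem:push}(3), we have $\Phi_f\,\pi_*=\pi_*\Phi_{f\pi}$ for every proper morphism $\pi$ from a smooth scheme to $X$. If $f\pi=0$, then $\Phi_{f\pi}$ is the identity. So $\Phi_f$ fixes the characteristic cycle of any scheme mapping to $X_0$.

Put $Y_0=g^{-1}(X_0)$. In $K_0(\Var_X)$ we have $[X]=[Y]-[Y_0]+[X_0]$. Apply $\Phi_f\circ\CC_X$ and use Lemma~\ref{lem:monomial}:
\[ \lim\Gamma(df/s)=\sum_{I\neq\emptyset}\CC_X(E_I^\circ,1-\psi_I)-\CC_X([Y_0])+\CC_X([X_0]). \]
The $E_I^\circ$ partition $Y_0$, so the first formula follows from \eqref{eq:critcone}.

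Over $X_0\setminus Z$ the map $g$ is an isomorphism and $\psi_I=1$. These terms cancel, and we are left with cycles of schemes mapping to $Z$. If $Z$ is projective, the identity therefore persists on a smooth projective compactification of $X$. Pushing forward to $\Spec k$ gives the second formula.
\end{proof}

The motivic nearby cycle of Denef and Loeser (\cite{DL}), with its monodromy forgotten, is
\[ \Psi_f=\sum_{I\ne\emptyset}(1-[\A^1])^{|I|-1}[\widetilde E_I^\circ\to X_0]. \]
Here $\widetilde E_I^\circ\to E_I^\circ$ is the \'etale cover given locally by $u_I\tau^{d_I}=1$, where $d_I=\gcd(m_i:i\in I)$. Its fibre $\Psi_{f,z}$ is the motivic Milnor fibre at $z$.

\begin{cor}\label{cor:motivic}
Suppose that all positive integers are squares in $k$; for instance, $k$ may be real closed or contain $\overline{\Q}$.

1. On a critical locus as above, $\nu_Z(z)=(-1)^n(1-\chi_c(\Psi_{f,z}))$.

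2. Let $Z=\coprod Z_j$ be a finite partition of a projective scheme with an oriented symmetric obstruction theory into locally closed subsets. Suppose that $Z_j$ has an open neighbourhood which is isomorphic, with this structure, to the critical locus of a function $f_j$ as above on a smooth $n_j$-fold. Then
\[ \DT(Z)=\sum_j(-1)^{n_j}\chi_c\big([Z_j]-\Psi_{f_j}|_{Z_j}\big). \]
\end{cor}

\begin{proof}
Under the hypothesis on $k$, the trace form of $\widetilde E_I^\circ$ over $E_I^\circ$ has Witt class $1$ if $d_I$ is odd and $1+\qf{u_I}$ if $d_I$ is even. Also $P(I)=Q(I)=2^{|I|-1}$. Comparing ranks and Witt classes, we find that $\psi_I$ is the fibrewise Euler characteristic of $(1-[\A^1])^{|I|-1}[\widetilde E_I^\circ]$ over $E_I^\circ$. Apply Proposition~\ref{prop:fubini} on $Y$ and push forward to $X$. Theorem~\ref{thm:crit} becomes
\[ \CC_X(\nu_Z)=(-1)^n\,\CC_X([X_0]-\Psi_f). \]
Now (1) follows from Proposition~\ref{prop:fubini} on $X$ and Theorem~\ref{thm:iso}. For (2), Proposition~\ref{prop:fubini} on a projective space containing $Z$ gives $\int_{Z_j}\chi_a=\chi_c(a)$ for every $a\in K_0(\Var_{Z_j})$. Combine this with (1) and Theorem~\ref{thm:main}.
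\end{proof}

\begin{rem}
The hypothesis on $k$ is necessary for (1). For $f=x^d$ on $\A^1$, with $d\ge2$, Theorem~\ref{thm:crit} gives
\[ \nu_Z(0)=-(1-\chi_c(\Psi_{f,0}))+(1-\qf{d}). \]
Multiplicities also enter where components cross. For $f=xy^3$ on $\A^2$, the function $\nu_Z$ equals $\qf{-3}$ at the origin and $-h$ on the rest of the line $y=0$.
\end{rem}

\section{Future directions}

Behrend's theorem holds for Deligne--Mumford stacks, and we have treated only schemes. The obstacle is that $\GW$ is not an \'etale sheaf. An extension to stacks would be a first step towards wall-crossing formulas in $\GW(k)$.

Over a general field, one would like to compare $\DT$ with motivic Donaldson--Thomas invariants through a homomorphism which takes the monodromy into account. Theorem~\ref{thm:crit} prescribes the values of such a homomorphism on vanishing cycles, but we have not constructed one.

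Finally, characteristic zero enters through resolution, weak factorization and the description of conic Lagrangians. We do not know what form Theorem~\ref{int1} should take in positive characteristic.

\begin{thebibliography}{AKMW}

\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem[AT]{AT} D. Abramovich and M. Temkin, \emph{Functorial factorization of birational maps for qe schemes in characteristic 0}, Algebra Number Theory \textbf{13} (2019).

\bibitem[Alu]{Alu} P. Aluffi, \emph{Limits of Chow groups, and a new construction of Chern--Schwartz--MacPherson classes}, Pure Appl. Math. Q. \textbf{2} (2006).

\bibitem[AB+]{AB} N. Arcila-Maya, C. Bethea, M. Opie, K. Wickelgren and I. Zakharevich, \emph{Compactly supported $\A^1$-Euler characteristic and the Hochschild complex}, Topology Appl. \textbf{316} (2022).

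\bibitem[Azo]{Az} R. Azouri, \emph{Motivic Euler characteristic of nearby cycles and a generalized quadratic conductor formula}, arXiv preprint (2021).

\bibitem[BW]{BW} T. Bachmann and K. Wickelgren, \emph{Euler classes: six-functors formalism, dualities, integrality and linear subspaces of complete intersections}, J. Inst. Math. Jussieu \textbf{22} (2023).

\bibitem[Beh]{Beh} K. Behrend, \emph{Donaldson--Thomas type invariants via microlocal geometry}, Ann. of Math. \textbf{170} (2009).

\bibitem[BBS]{BBS} K. Behrend, J. Bryan and B. Szendr\H{o}i, \emph{Motivic degree zero Donaldson--Thomas invariants}, Invent. Math. \textbf{192} (2013).

\bibitem[BF]{BF} K. Behrend and B. Fantechi, \emph{The intrinsic normal cone}, Invent. Math. \textbf{128} (1997).

\bibitem[Bit]{Bit} F. Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. \textbf{140} (2004).

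\bibitem[DJK]{DJK} F. D\'eglise, F. Jin and A. A. Khan, \emph{Fundamental classes in motivic homotopy theory}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem[DL]{DL} J. Denef and F. Loeser, \emph{Geometry on arc spaces of algebraic varieties}, European Congress of Mathematics (Barcelona, 2000), Progr. Math. \textbf{201}, Birkh\"auser, 2001.

\bibitem[EW]{EW} F. Espreafico and J. Walcher, \emph{On motivic and arithmetic refinements of Donaldson--Thomas invariants}, arXiv preprint (2023).

\bibitem[Fas]{Fas} J. Fasel, \emph{Lectures on Chow--Witt groups}, Contemp. Math. \textbf{745}, Amer. Math. Soc., 2020.

\bibitem[Gin]{Gin} V. Ginzburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. \textbf{84} (1986).

\bibitem[KW]{KW} J. L. Kass and K. Wickelgren, \emph{The class of Eisenbud--Khimshiashvili--Levine is the local $\A^1$-Brouwer degree}, Duke Math. J. \textbf{168} (2019).

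\bibitem[Ken]{Ken} G. Kennedy, \emph{MacPherson's Chern classes of singular algebraic varieties}, Comm. Algebra \textbf{18} (1990).

\bibitem[Lev20]{LevAsp} M. Levine, \emph{Aspects of enumerative geometry with quadratic forms}, Doc. Math. \textbf{25} (2020).

\bibitem[Lev21]{LevCone} M. Levine, \emph{The intrinsic stable normal cone}, Algebr. Geom. \textbf{8} (2021).

\bibitem[LPS]{LPS} M. Levine, S. Pepin Lehalleur and V. Srinivas, \emph{Euler characteristics of homogeneous and weighted-homogeneous hypersurfaces}, Adv. Math. \textbf{441} (2024).

\bibitem[LR]{LR} M. Levine and A. Raksit, \emph{Motivic Gau{\ss}--Bonnet formulas}, Algebra Number Theory \textbf{14} (2020).

\bibitem[LV]{LV} M. Levine and A. M. Viergever, \emph{Quadratic Donaldson--Thomas invariants for $(\PP^1)^3$ and some other smooth proper toric threefolds}, arXiv preprint (2025).

\bibitem[Mor]{Mor} F. Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. \textbf{2052}, Springer, 2012.

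\bibitem[SV]{SV} W. Schmid and K. Vilonen, \emph{Characteristic cycles of constructible sheaves}, Invent. Math. \textbf{124} (1996).

\end{thebibliography}

\end{document}
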